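\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Un}{\mathrm{U}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{The spectral gap of a quantum particle\\ on a flag manifold with an arbitrary invariant metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\textbf{Abstract.} We compute the first eigenvalue of the Laplace-Beltrami operator, together with its eigenspace, for every invariant metric on every complete or partial flag manifold of $\SU(N)$. It equals the spectral gap of a weighted graph with one vertex for each step of the flag. No integrability or `nested' structure of the metric is assumed. It follows that the associated $\SU(N)$ spin chain has the same gap at all values of the spin. The method also proves, for all weighted graphs, the conjecture of Alon and Puder on spectral gaps in unitary groups.

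\tableofcontents

\section{Introduction}

On a compact homogeneous space the Laplace-Beltrami operator splits into finite matrices, one for each irreducible representation of the symmetry group. This does not solve the spectral problem, since the matrices are infinite in number and typically unbounded in size. Even to find the first positive eigenvalue $\Lambda_1$, which is the energy gap of a free quantum particle, one has to control all of them at once. Formulas for $\Lambda_1$ that hold for all invariant metrics on a given space are therefore rare. They are known, for example, for the three-sphere~\cite{Lau18} and the other manifolds underlying compact rank one symmetric spaces~\cite{BLP}. General estimates in terms of the diameter are studied in~\cite{Lau20}.

Our subject is the family of flag manifolds
\begin{gather}
\cF_{d_1,\ldots,d_m}=\frac{\Un(N)}{\Un(n_1)\times\cdots\times \Un(n_m)}\,,\qquad d_a=n_1+\cdots+n_a\,,\quad d_m=N\,,\quad m\geq 2\,.
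\end{gather}
We represent a point by a unitary matrix $U=(u_1\cdots u_N)$, whose columns are grouped into consecutive blocks $B_1,\ldots,B_m$ of sizes $n_1,\ldots,n_m$. Writing $\bar u\circ v$ for the Hermitian product, the general invariant metric is~\cite{Arv}\footnote{The factor $4$ makes $\cF_{1,2}$ with $\alpha_{12}=1$ the unit sphere. The eigenvalues are then normalised as in~\cite{BK24}.}
\begin{gather}\label{metric}
ds^2=\sum_{a<b}\frac{4}{\alpha_{ab}}\sum_{i\in B_a,\; j\in B_b}|\bar u_i\circ du_j|^2\,,\qquad \alpha_{ab}=\alpha_{ba}>0\,.
\end{gather}

The spectrum of the normal metric was found by Yamaguchi~\cite{Yam}. Bykov and Kuzovchikov~\cite{BK24} related the problem to an $\SU(N)$ spin chain, and found the spectrum and the geodesics for metrics with `nested' structure. Later they treated all metrics on $\cF_{1,2,3}$ by Bethe ansatz and identified the metrics $\alpha_{ij}=(t_i-t_j)/(z_i-z_j)$ on $\cF_{1,\ldots,N}$ with Gaudin models~\cite{BK25}. The first eigenvalue has also been studied for K\"ahler metrics~\cite{PP} and for canonical variations of the normal metric~\cite{GL}. All these families have $O(m)$ parameters, whereas~(\ref{metric}) has $m(m-1)/2$.

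Here we remove all restrictions on the metric, as far as the bottom of the spectrum is concerned. Consider the $m\times m$ matrix $L$ given by
\begin{gather}\label{Ldef}
(L\varphi)_a=\sum_{b\neq a}\alpha_{ab}\,n_b\,(\varphi_a-\varphi_b)\,.
\end{gather}
Our main result, Proposition~\ref{main}, is that for \emph{every} metric~(\ref{metric})
\begin{gather}\label{result}
\Lambda_1=\textrm{the smallest positive eigenvalue of }L\,.
\end{gather}
We also find the eigenspace and all eigenvalues in an explicit interval above $\Lambda_1$, and give a sharp lower bound in each representation. We do not compute the rest of the spectrum, or the geodesics, for a general metric.

Two theorems from probability theory are closest to~(\ref{result}). The first is Aldous' spectral gap conjecture for the symmetric group, proved by Caputo, Liggett and Richthammer~\cite{CLR}. In our setting it covers the finitely many representations present in the spin chain of the lowest spin, and we use it as an input. The second is the theorem of Kim and Sau~\cite{KS} on the inclusion process, which covers the representations with highest weights $(k,0,\ldots,0,-k)$. The difficulty lies in the remaining representations. Alon and Puder~\cite{AP} met the same difficulty for random walks on $\Un(N)$ defined by weighted graphs and hypergraphs. They conjectured that the gap is always attained in $(1,0,\ldots,0,-1)$ or $(2,0,\ldots,0,-2)$, and proved this for mean-field weights and for hyperedges of size at least $N-1$. Caputo, Quattropani and Sau~\cite{CQS} proved the part of the conjecture concerning $(k,0,\ldots,0,-k)$ and left the rest open. The new step in the present paper is a reduction of an \emph{arbitrary} representation to a problem about functions on pairs of sites. It gives both~(\ref{result}) and the Alon-Puder conjecture for all weighted graphs.

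We proceed from small $N$ to large $N$. In Section~\ref{su2} we compare the Laplacian on the sphere with the antipodal map and write the Laplacian on a flag manifold as a sum over pairs of sites. Section~\ref{su3} contains an estimate for three sites. The central inequality, Proposition~\ref{gap}, is proved in Section~\ref{sun} and applied to the spin chain. In Section~\ref{partial} we deduce~(\ref{result}) and give examples, and Section~\ref{group} is devoted to the unitary group itself. The case $N=4$ needs additional estimates, which are given in the appendices.

\section{$\SU(2)$ case}\label{su2}

\subsection{The sphere and its antipodal map.}
Let $A$ be minus the Laplacian on the unit sphere $\cF_{1,2}$, and let $s$ be the interchange $u_1\leftrightarrow u_2$, which is the antipodal map. On harmonics of spin $\ell$ one has $A=\ell(\ell+1)$ and $s=(-1)^\ell$. Denote by $Q$ the orthogonal projector onto $\ell\geq1$, and by $R$ the one onto $\ell=2,4,6,\ldots$ A comparison of eigenvalues gives
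\begin{gather}\label{sphere}
A\geq (1-s)+6R\,,\qquad\qquad 2Q=(1-s)+2R\,.
\end{gather}
Moreover, $A=1-s$ for $\ell\leq 1$.

\subsection{Pairs of sites.}\label{pairs}
Let $V$ be an irreducible unitary representation of $\Un(N)$ with highest weight $\mu=(\mu_1\geq\cdots\geq\mu_N)$, and let $E_{ij}$ be the matrix units acting in $V$. We write $V_0$ for the subspace fixed by the diagonal torus $T$. It is non-zero only if $\sum\mu_i=0$.

By the Peter-Weyl theorem, $L^2(\cF_{1,\ldots,N})$ is spanned by the functions $\la w,Uv\ra$ with $w\in V$ and $v\in V_0$. The Laplace-Beltrami operator acts on $v$ as the sum of squares of an orthonormal basis of the tangent space, viewed as a subspace of $\mathfrak u(N)$~\cite{MU}. For~(\ref{metric}) such a basis is formed by $\frac12\sqrt{\alpha_{ij}}\,(E_{ij}-E_{ji})$ and $\frac{\mathrm i}{2}\sqrt{\alpha_{ij}}\,(E_{ij}+E_{ji})$. Hence $-\triangle$ acts in $V_0$ as
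\begin{gather}\label{Hdef}
\cH=\sum_{i<j}\alpha_{ij}A_{ij}\,,\qquad A_{ij}=\tfrac12\left(E_{ij}E_{ji}+E_{ji}E_{ij}\right).
\end{gather}
Here $A_{ij}$ is the Casimir operator of the subgroup $\SU(2)_{ij}$ that acts on the coordinates, or `sites', $i$ and $j$. On $V_0$ it equals $E_{ij}E_{ji}$ and has eigenvalues $\ell(\ell+1)$ with integer $\ell$. We define the projectors $Q_{ij}$ and $R_{ij}$ in $V_0$ by the same conditions on $\ell$ as above.

Permutation matrices make $V_0$ a unitary representation of the symmetric group $S_N$, and conjugation by them permutes the indices of $A_{ij},Q_{ij},R_{ij}$. The transposition $s_{ij}$ differs from the Weyl element of $\SU(2)_{ij}$ by an element of $T$, so it acts in $V_0$ as $(-1)^\ell$. Thus~(\ref{sphere}) holds for every pair of sites, and
\begin{gather}\label{HIR}
\cH\geq\cI+6\cR\,,\qquad\textrm{where}\qquad \cI:=\sum_{i<j}\alpha_{ij}(1-s_{ij})\,,\quad \cR:=\sum_{i<j}\alpha_{ij}R_{ij}\,.
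\end{gather}

\section{$\SU(3)$ case}\label{su3}

Projectors $Q_{ij}$ attached to disjoint pairs commute. In this section we estimate the relative position of those attached to overlapping pairs.

\subsection{Harmonics on projective space.}\label{harm}
We need the following classical facts (see, e.g.,~\cite{Fol}). The irreducible representations of $\Un(n)$ with a non-zero vector fixed by $\Un(n-1)\times\Un(1)$ are those occurring in $L^2(\CP^{n-1})$. They are the spaces $V^{(k)}$ of harmonic polynomials of bidegree $(k,k)$ on $\CC^n$, with highest weights $(k,0,\ldots,0,-k)$. The fixed unit vector $e$ is unique up to a phase, and $\la e,Ue\ra$ is the normalised Jacobi polynomial $P_k^{(n-2,0)}(2|U_{nn}|^2-1)/P_k^{(n-2,0)}(1)$. In particular, for every permutation $\sigma$ that moves the index $n$,
\begin{gather}\label{overlap}
\la e,\sigma e\ra=(-1)^k\binom{k+n-2}{k}^{-1}.
\end{gather}

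\subsection{Three projectors.}
Let $N\geq3$ and
\begin{gather}
M:=Q_{12}+Q_{13}+Q_{23}\,.
\end{gather}
Restricting $V$ to $\Un(3)\times\Un(1)^{N-3}$, we decompose $V_0$ into an orthogonal sum of zero weight spaces of irreducible representations of $\Un(3)$. Each summand is preserved by $M$.

\begin{lem}\label{three}
One has $M=0$ on the trivial summands and $M\geq\frac43$ on all others. Consequently $M^2\geq\frac43M$ on $V_0$. On the summands of type $V^{(k)}$ with $k\geq3$ one has $M\geq\frac85$.
\end{lem}

\begin{proof}
The claim for trivial summands is clear. The operator $1-Q_{12}$ projects onto the vectors fixed by $\Un(2)\times\Un(1)$. If a summand has no such vectors, then $M=3$ on it. Otherwise it is of type $V^{(k)}$, and $3-M$ is the sum of the rank one projectors onto $e$, $s_{13}e$ and $s_{23}e$. By~(\ref{overlap}), the scalar product of any two of these vectors is $t=(-1)^k/(k+1)$. The non-zero eigenvalues of $3-M$ are those of the Gram matrix, so they lie in $\{1+2t,\,1-t\}$. Finally, $-\frac12\leq t\leq\frac13$ for $k\geq1$, and $-\frac14\leq t\leq\frac15$ for $k\geq3$.
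\end{proof}

The value $\frac43$ is the three-site case of the mean-field gap found in~\cite{AP}. Local inequalities of the form $M^2\geq cM$ are a standard tool for bounding gaps~\cite{Kna,Cap}.

\section{Generalization to higher $N$}\label{sun}

In this section the weights $\alpha_{ij}\geq0$, $1\leq i<j\leq N$, are arbitrary and may vanish.

\subsection{The graph Laplacian.}
For complete flags,~(\ref{Ldef}) is the Laplacian of the graph with edge weights $\alpha_{ij}$. Let $\lambda=\lambda(\alpha)\geq0$ be its lowest eigenvalue on vectors with zero sum, so that
\begin{gather}\label{poinc}
\sum_{i<j}\alpha_{ij}|F_i-F_j|^2\geq\lambda\Big(\sum_i|F_i|^2-\frac1N\Big|\sum_iF_i\Big|^2\Big)\qquad\textrm{for all }F\in\CC^N.
\end{gather}
For the adjoint representation $V^{(1)}$, the space $V_0$ consists of traceless diagonal matrices. Only the spins $\ell\leq1$ occur there, so that $\cH=\cI=L$. Our aim is to show that no other representation gives a lower eigenvalue.

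\begin{prop}\label{gap}
Let $N\geq2$ and $\alpha_{ij}\geq0$. Then $\cH\geq\lambda$ on $V_0$ for every non-trivial irreducible representation $V$ of $\Un(N)$.
\end{prop}

For $N=2$ this says that $\alpha_{12}\,\ell(\ell+1)\geq2\alpha_{12}$ for $\ell\geq1$, so in the proof we assume $N\geq3$. We rely on the following theorem.

\begin{prop}[{\cite[Theorem 1.1]{CLR}}]\label{aldous}
Let $\alpha_{ij}\geq0$. Then $\cI\geq\lambda$ in every finite-dimensional unitary representation of $S_N$ that has no non-zero invariant vectors.
\end{prop}

We call the $S_N$-invariant vectors of $V_0$ \emph{symmetric} and denote by $\Pi$ the orthogonal projector onto them. They lie in the kernel of $\cI$, so the missing energy has to come from $\cR$. However, $\cR$ does not commute with $\Pi$, and the contribution of $\Pi v$ to $\la v,\cR v\ra$ may be cancelled by that of $v-\Pi v$. We will show that any such cancellation is paid for by an excess of $\cI$ over $\lambda$.

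\subsection{Reduction to functions on pairs.}\label{reduction}
Let $W$ be the space of complex functions $g_{ij}=g_{ji}$ on pairs $i\neq j$, with the norm $\|g\|^2=\sum_{i<j}|g_{ij}|^2$. Every $g\in W$ can be written uniquely as
\begin{gather}\label{decomp}
g_{ij}=\rho+(\varphi_i+\varphi_j)+h_{ij}\,,\qquad \sum_i\varphi_i=0\,,\qquad \sum_{j\neq i}h_{ij}=0\quad\textrm{for all }i\,.
\end{gather}
We denote the three terms by $g^{(0)},g^{(1)},g^{(2)}$. They define an orthogonal $S_N$-invariant decomposition $W=W_0\oplus W_1\oplus W_2$, where $W_2=0$ for $N=3$. The invariant vectors form $W_0$. Hence, by Proposition~\ref{aldous},
\begin{gather}\label{Xdef}
X_r(\nu):=\la g^{(r)},(\cI-\nu)\,g^{(r)}\ra\geq0\qquad\textrm{for }r=1,2\textrm{ and }\nu\leq\lambda\,.
\end{gather}
We also set
\begin{gather}
D:=\sum_{i<j}\alpha_{ij}|g_{ij}|^2\,.
\end{gather}
The first step is to attach to a vector $v\in V_0$ a family of test vectors labelled by pairs.

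\begin{lem}\label{test}
Let $V$ be non-trivial and irreducible, and let $v\in V_0$ satisfy $\Pi v\neq0$. There are unit vectors $Y_{ij}=Y_{ji}\in V_0$, $i\neq j$, such that
\begin{enumerate}
\item[(a)] $\sigma Y_{ij}=Y_{\sigma(i)\sigma(j)}$ for all $\sigma\in S_N$, and $R_{ij}Y_{ij}=Y_{ij}$;
\item[(b)] $\sum_{i<j}Y_{ij}$ is a non-zero multiple of $\Pi v$;
\item[(c)] the numbers $q:=\la Y_{12},Y_{13}\ra$ and $q':=\la Y_{12},Y_{34}\ra$ are real, with $q\geq\frac16$ and $0\leq q'\leq1$. (For $N=3$ we put $q'=0$.)
\end{enumerate}
\end{lem}

\begin{proof}
The operator $\mathcal Q:=\sum_{i<j}Q_{ij}$ commutes with $S_N$. A vector in its kernel is fixed by $T$ and by all the $\SU(2)_{ij}$, hence by $\Un(N)$, and so it is zero. Therefore $\mathcal Q^{-1}\Pi v$ is a non-zero symmetric vector. Its images under the $Q_{ij}$ have equal norms and a non-zero sum. We may thus choose a multiple $\psi$ of it for which
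\begin{gather}
Y_{ij}:=Q_{ij}\psi
\end{gather}
are unit vectors. This gives (b) and the first part of (a). Since $s_{ij}\psi=\psi$, the vector $\psi$ contains only even spins of $\SU(2)_{ij}$. Hence $Y_{ij}=R_{ij}\psi$, which completes (a).

The number $q$ is real because $s_{23}$ interchanges $Y_{12}$ and $Y_{13}$. By Lemma~\ref{three},
\begin{gather}
3+6q=\|M\psi\|^2\geq\tfrac43\la\psi,M\psi\ra=4\,.
\end{gather}
Since $Q_{12}$ and $Q_{34}$ commute, $q'=\|Q_{34}Y_{12}\|^2\in[0,1]$.
\end{proof}

Define the $S_N$-equivariant map
\begin{gather}
J:V_0\to W\,,\qquad (Jw)_{ij}=\la Y_{ij},w\ra\,,\qquad J^\dagger g=\sum_{i<j}g_{ij}Y_{ij}\,.
\end{gather}
The operator $JJ^\dagger$ is the Gram matrix of the $Y_{ij}$. Summing $g^{(r)}$ over the pairs that share exactly one index with $\{i,j\}$ multiplies $g^{(r)}_{ij}$ by $2(N-2)$, $N-4$, $-2$ for $r=0,1,2$, respectively. Summing over the pairs disjoint from $\{i,j\}$ multiplies it by $\binom{N-2}{2}$, $-(N-3)$, $1$. Thus $JJ^\dagger$ acts on $W_r$ as the scalar $\gamma_r$, where
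\begin{gather}\label{gammas}
\begin{aligned}
\gamma_0&=1+2(N-2)\,q+\tbinom{N-2}{2}\,q'\,,\\
\gamma_1&=1+(N-4)\,q-(N-3)\,q'\,,\\
\gamma_2&=1-2q+q'\,.
\end{aligned}
\end{gather}
If $J^\dagger W_r\neq0$, then $\gamma_r>0$. If $J^\dagger W_r=0$, then $(Jv)^{(r)}=0$, and all terms with the index $r$ are to be omitted below.

\begin{lem}\label{transfer}
Let $v$ be as in Lemma~\ref{test} and put $g=Jv$. For all $c\geq0$ and $\nu\leq\lambda$,
\begin{gather}\label{Phi}
\gamma_0\,\la v,(\cI+c\cR-\nu)\,v\ra\;\geq\;\Phi_{c,\nu}(g):=c\gamma_0D+\frac{\gamma_0}{\gamma_1}X_1(\nu)+\frac{\gamma_0}{\gamma_2}X_2(\nu)-\nu\|g^{(0)}\|^2\,.
\end{gather}
\end{lem}

\begin{proof}
Since $Y_{ij}$ is a unit vector in the image of $R_{ij}$, we have $\|R_{ij}v\|\geq|g_{ij}|$. Hence $\la v,\cR v\ra\geq D$.

The space $V_0$ is the orthogonal sum of the $S_N$-invariant subspaces $J^\dagger W_r$ and $\ker J$, and $\cI$ preserves each of them. The corresponding decomposition of $v$ is
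\begin{gather}\label{vdec}
v=\sum_r\gamma_r^{-1}J^\dagger g^{(r)}+v'\,,\qquad Jv'=0\,.
\end{gather}
The map $\gamma_r^{-1/2}J^\dagger$ is an equivariant isometry on $W_r$. Therefore
\begin{gather}
\la v,(\cI-\nu)v\ra=-\frac{\nu}{\gamma_0}\|g^{(0)}\|^2+\frac{X_1(\nu)}{\gamma_1}+\frac{X_2(\nu)}{\gamma_2}+\la v',(\cI-\nu)v'\ra\,.
\end{gather}
The projector $\Pi$ preserves the same subspaces, and $\Pi v\in J^\dagger W_0$ by Lemma~\ref{test}(b). It follows that $\Pi v'=0$. The last term is then non-negative by Proposition~\ref{aldous}, applied to $\ker\Pi$.
\end{proof}

The representation $V$ now enters only through the two numbers $q$ and $q'$.

\subsection{An inequality for functions on pairs.}
To bound $\Phi_{c,\nu}$ we freeze one index of $g$ and apply~(\ref{poinc}) in the other. This idea is taken from the treatment of the inclusion process in~\cite{KS}. We need a version that keeps the three components of $g$ separate.

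\begin{lem}\label{twobody}
For every $g\in W$,
\begin{gather}\label{key}
ND+X_1(\lambda)+\frac N2X_2(\lambda)\geq\lambda\Big(\|g^{(0)}\|^2+\|g^{(1)}\|^2+\frac N2\|g^{(2)}\|^2\Big).
\end{gather}
\end{lem}

\begin{proof}
In the notation of~(\ref{decomp}), with $\|\varphi\|^2=\sum_i|\varphi_i|^2$, one has
\begin{gather*}
\|g^{(0)}\|^2=\tbinom N2|\rho|^2\,,\qquad\|g^{(1)}\|^2=(N-2)\|\varphi\|^2\,,\\
\la g^{(1)},\cI g^{(1)}\ra=(N-2)\sum_{i<j}\alpha_{ij}|\varphi_i-\varphi_j|^2\,,\qquad
\la g^{(2)},\cI g^{(2)}\ra=\sum_{i<j}\alpha_{ij}\sum_{k\neq i,j}|h_{ik}-h_{jk}|^2\,.
\end{gather*}
Put $h_{kk}=0$ and define vectors $F^1,\ldots,F^N\in\CC^N$ by
\begin{gather}
F^k_i=\frac2N\varphi_i+h_{ik}-\delta_{ik}\,(\rho+2\varphi_k)\,.
\end{gather}
Fix $i\neq j$ and write $d=\varphi_i-\varphi_j$. Then
\begin{gather*}
F^i_j-F^i_i=g_{ij}+\frac{N-2}{N}\,d\,,\qquad F^j_i-F^j_j=g_{ij}-\frac{N-2}{N}\,d\,,\\
F^k_i-F^k_j=\frac2N\,d+h_{ik}-h_{jk}\qquad(k\neq i,j)\,.
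\end{gather*}
Since $\sum_{k\neq i,j}(h_{ik}-h_{jk})=0$, the cross terms cancel in the sum of squares:
\begin{gather}\label{edges}
\sum_k|F^k_i-F^k_j|^2=2|g_{ij}|^2+\frac{2(N-2)}{N}|d|^2+\sum_{k\neq i,j}|h_{ik}-h_{jk}|^2\,.
\end{gather}
Next, $\sum_iF^k_i=-(\rho+2\varphi_k)$, so that
\begin{align}
\sum_k\Big(\sum_i|F^k_i|^2-\frac1N\Big|\sum_iF^k_i\Big|^2\Big)
&=\Big(\frac4N-\frac8N\Big)\|\varphi\|^2+2\|g^{(2)}\|^2+\frac{N-1}{N}\big(N|\rho|^2+4\|\varphi\|^2\big)\nonumber\\
&=\frac2N\|g^{(0)}\|^2+\frac4N\|g^{(1)}\|^2+2\|g^{(2)}\|^2\,.\label{variances}
\end{align}
We apply~(\ref{poinc}) to each $F^k$, sum over $k$ and multiply by $N/2$. By~(\ref{edges}) and~(\ref{variances}) the result is
\begin{gather*}
ND+\la g^{(1)},\cI g^{(1)}\ra+\frac N2\la g^{(2)},\cI g^{(2)}\ra\geq\lambda\left(\|g^{(0)}\|^2+2\|g^{(1)}\|^2+N\|g^{(2)}\|^2\right),
\end{gather*}
which is~(\ref{key}).
\end{proof}

\subsection{The lower bound.}

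\begin{proof}[Proof of Proposition~\ref{gap}]
Let $v\in V_0$. If $\Pi v=0$, then $\la v,\cH v\ra\geq\lambda\|v\|^2$ by~(\ref{HIR}) and Proposition~\ref{aldous}. Otherwise, by~(\ref{HIR}) and Lemma~\ref{transfer}, it suffices to show that $\Phi_{6,\lambda}(g)\geq0$. The quantities $D$, $X_1(\lambda)$ and $X_2(\lambda)$ are non-negative, so this follows from Lemma~\ref{twobody} whenever
\begin{gather}\label{conds}
6\gamma_0\geq N\,,\qquad\gamma_0\geq\gamma_1\,,\qquad\gamma_0\geq\frac N2\gamma_2\,.
\end{gather}
We use~(\ref{gammas}) together with $q\geq\frac16$ and $q'\geq0$. First, $6\gamma_0\geq2(N+1)$ and $\gamma_0-\gamma_1\geq Nq$, so the first two conditions hold. The third is not needed for $N=3$. For $N\geq5$ it holds because
\begin{gather}
\gamma_0-\frac N2\gamma_2=1-\frac N2+(3N-4)\,q+\frac{N^2-6N+6}{2}\,q'\geq\frac13\,.
\end{gather}
For $N=4$ we have $\gamma_2=\gamma_0-6q\leq\gamma_0-1$, so the third condition holds if $\gamma_0\leq2$. In the remaining case, $N=4$ and $\gamma_0>2$, Lemma~\ref{four} of Appendix~\ref{appA} gives $\Phi_{6,\lambda}(g)\geq\Phi_{2,\lambda}(g)\geq0$.
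\end{proof}

\subsection{Gap of the spin chain.}
The spin chain of~\cite{BK24} has $N$ sites, each carrying the $p$-th symmetric power $\mathrm{Sym}(p)$ of the fundamental representation of $\SU(N)$. With generators normalised by $\mathrm{Tr}(\tau^a\tau^b)=\delta^{ab}$ in the fundamental representation, its Hamiltonian is
\begin{gather}
\cH_p=\sum_{i<j}\alpha_{ij}\Big(\sum_aS^a_iS^a_j+p+\frac{p^2}{N}\Big).
\end{gather}
This operator is known to be a truncation of $-\triangle$~\cite{BK24,BKK}. We include the short algebraic argument for this fact in the proof below.

\begin{prop}
Let $\alpha_{ij}\geq0$. For every $p\geq1$ the Hamiltonian $\cH_p$ annihilates the unique singlet in $\mathrm{Sym}(p)^{\otimes N}$, and its lowest eigenvalue on the orthogonal complement of the singlet is $\lambda$. In particular, the gap does not depend on $p$.
\end{prop}

\begin{proof}
Realise $\mathrm{Sym}(p)^{\otimes N}$ as the space of polynomials in $z_1,\ldots,z_N\in\CC^N$ that are homogeneous of degree $p$ in each $z_i$. The operators $E_{ij}=\sum_kz_i^k\,\partial/\partial z_j^k$ generate a second action of $\Un(N)$, commuting with the spin rotations. The completeness relation for the $\tau^a$ gives $\sum_aS^a_iS^a_j=E_{ij}E_{ji}-p-p^2/N$. By $(\mathrm{GL}_N,\mathrm{GL}_N)$ duality~\cite{How}, the polynomials of total degree $pN$ decompose under the two actions as $\bigoplus_\kappa V_\kappa\otimes V_\kappa$, where $\kappa$ runs over Young diagrams with $pN$ boxes and at most $N$ rows. Our homogeneity condition selects the weight $(p,\ldots,p)$ in the second factor. After a twist by $\det^{-p}$ this weight space becomes $V_0$ for the highest weight $\mu_i=\kappa_i-p$. Thus $\cH_p$ is a direct sum of copies of the operators~(\ref{Hdef}), taken over all $\mu$ with $\sum\mu_i=0$ and $\mu_N\geq-p$. The trivial representation occurs once, and the adjoint one is always present. The claim follows from Proposition~\ref{gap}.
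\end{proof}

\section{Partial flag manifolds}\label{partial}

We now prove the main result, for partial and complete flags together. The sum $\sum_{i<j}A_{ij}$ acts on $V_0$ as half of the quadratic Casimir operator, that is, as the scalar
\begin{gather}\label{casimir}
C(\mu)=\frac12\sum_{i=1}^N\mu_i(\mu_i-2i)=\frac12\sum_{i=1}^N\mu_i^2+\sum_{l=1}^{N-1}(\mu_1+\cdots+\mu_l)\,.
\end{gather}
The adjoint representation has $C=N$. For any other $\mu\neq0$ the positive entries have a sum $k\geq2$. Then $\sum\mu_i^2\geq4$ and $\mu_1+\cdots+\mu_l\geq\min(l,N-l,k)$, so that
\begin{gather}\label{casbound}
C(\mu)\geq\max\,(N+1,\;2N-2)\,.
\end{gather}
The matrix~(\ref{Ldef}) is self-adjoint and non-negative for the norm $\sum n_a|\varphi_a|^2$, and its kernel consists of the constants. Let $\pi_a=\sum_{i\in B_a}u_i\otimes\bar u_i$ be the projector onto the $a$-th plane of the flag, and let $\alpha_{\min}=\min_{a<b}\alpha_{ab}$.

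\begin{prop}\label{main}
Let $\cF_{d_1,\ldots,d_m}$ carry an arbitrary invariant metric~(\ref{metric}), and let $\lambda$ be the smallest positive eigenvalue of the matrix~(\ref{Ldef}).
\begin{enumerate}
\item[(a)] The first positive eigenvalue of $-\triangle$ is $\Lambda_1=\lambda$. Its eigenspace is spanned by the functions
\begin{gather}\label{eigenf}
\sum_{a=1}^m\varphi_a\,\mathrm{Tr}(Z\pi_a)\,,\qquad L\varphi=\lambda\varphi\,,\quad Z\in\mathfrak{sl}(N,\CC)\,,
\end{gather}
and has dimension $(N^2-1)\dim\ker(L-\lambda)$.
\item[(b)] Every eigenvalue $\Lambda$ of $-\triangle$ arising from the highest weight $\mu\neq0$ satisfies
\begin{gather}\label{allreps}
\Lambda\geq\lambda+\alpha_{\min}\big(C(\mu)-N\big)\,.
\end{gather}
For the normal metric, where all $\alpha_{ab}$ coincide, this is an equality.
\item[(c)] In the interval $0<\Lambda<\lambda+(N-2)\,\alpha_{\min}$ the spectrum of $-\triangle$ is that of $L$, with multiplicities multiplied by $N^2-1$.
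\end{enumerate}
\end{prop}

\begin{proof}
As in~\cite{BK24}, we pass to complete flags by introducing large couplings inside the blocks. Put $\tilde\alpha_{ij}=\alpha_{ab}$ for $i\in B_a$, $j\in B_b$, $a\neq b$, and put $\tilde\alpha_{ij}=t\geq\alpha_{\min}$ if $i$ and $j$ lie in the same block. Functions on $\cF_{d_1,\ldots,d_m}$ correspond to the vectors $v\in V_0$ fixed by $\prod_a\Un(n_a)$. Such vectors are annihilated by $A_{ij}$ when $i,j$ lie in one block. By the computation of Section~\ref{pairs}, $-\triangle$ therefore acts on them as the operator $\cH(\tilde\alpha)$ of~(\ref{Hdef}), whatever the value of $t$.

The graph Laplacian with weights $\tilde\alpha$ acts as $L$ on vectors that are constant on the blocks. On vectors supported in $B_a$ and having zero sum it acts as the scalar $n_at+\sum_{b\neq a}n_b\alpha_{ab}$. Hence $\lambda(\tilde\alpha)=\lambda$ for large $t$.

Now subtract $\alpha_{\min}$ from all the weights. They stay non-negative, the graph gap decreases by $N\alpha_{\min}$, and $\cH$ decreases by the scalar $\alpha_{\min}C(\mu)$. Proposition~\ref{gap} for the new weights reads
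\begin{gather}
\cH(\tilde\alpha)-\alpha_{\min}C(\mu)\geq\lambda-N\alpha_{\min}\,,
\end{gather}
which is~(\ref{allreps}). For the normal metric $\Lambda=\alpha_{\min}C(\mu)$ and $\lambda=N\alpha_{\min}$. This proves (b).

By~(\ref{casbound}), all non-trivial representations other than the adjoint one have $\Lambda>\lambda$ and $\Lambda\geq\lambda+(N-2)\alpha_{\min}$. In the adjoint representation the fixed vectors are the diagonal matrices equal to $\varphi_a$ on $B_a$, with $\sum n_a\varphi_a=0$. The Laplacian acts on them as $L$, and their matrix elements have the form~(\ref{eigenf}). This proves (a) and (c).
\end{proof}

\subsection{Examples.}

\begin{itemize}
\item \emph{Three blocks.} For $m=3$ and any $n_1,n_2,n_3$, the non-zero eigenvalues of $L$ have the sum $\tau=\sum_{a<b}(n_a+n_b)\alpha_{ab}$, and
\begin{gather}
\Lambda_1=\frac\tau2-\sqrt{\frac{\tau^2}{4}-N\left(n_1\alpha_{12}\alpha_{13}+n_2\alpha_{12}\alpha_{23}+n_3\alpha_{13}\alpha_{23}\right)}\,.
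\end{gather}
On $\cF_{1,2,3}$ with $\alpha_{12}=\alpha$ and $\alpha_{13}=\alpha_{23}=\beta$ this is $\min(3\beta,\,2\alpha+\beta)$. These are the two adjoint eigenvalues in the spectrum found in~\cite{BK24}.

\item \emph{Nested metrics.} The metrics of~\cite{BK24} on $\cF_{1,\ldots,N}$ have $\alpha_{ij}=\sum_{I\ni i,j}c_I$. The sum runs over a family of `brackets' $I\subseteq\{1,\ldots,N\}$ with $|I|\geq2$, any two of which are nested or disjoint. The $c_I$ may have either sign, provided that all $\alpha_{ij}>0$. Then $L=\sum_Ic_I|I|\,P_I$, where $P_I$ projects onto the zero sum vectors supported in $I$. The images of the $P_I$ are strictly nested or orthogonal, and the minimisation over Young diagrams reduces to
\begin{gather}
\Lambda_1=\min_I\sum_{I'\supseteq I}c_{I'}\,|I'|\,.
\end{gather}

\item \emph{The K\"ahler-Einstein metric.} On $\cF_{1,\ldots,N}$ it is given by $\alpha_{ij}=1/|i-j|$. For $\varphi_i=i^k$ one has
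\begin{gather}
(L\varphi)_i=\sum_{r=0}^{k-1}i^{k-1-r}\Big(\sum_{j<i}j^r-\sum_{j>i}j^r\Big)=2\Big(1+\frac12+\cdots+\frac1k\Big)\,i^k+\textrm{lower powers of }i\,.
\end{gather}
Thus $L$ is triangular, and $\Lambda_1=2$ with multiplicity $N^2-1$. The multiplicity agrees with Matsushima's identification of the first eigenspace with the algebra of Killing fields~\cite{Mat}.
\end{itemize}

\section{The unitary group}\label{group}

\subsection{Left-invariant metrics.}
Consider any left-invariant metric on $\SU(N)$ that is also right-invariant under the diagonal torus. It is the orthogonal sum of the form~(\ref{metric}), with all $n_a=1$, and an arbitrary Euclidean metric on the Lie algebra of the torus. The latter defines a dual norm $|\xi|$ on the weights $\xi\in\mathbb Z^N/\mathbb Z(1,\ldots,1)$.

\begin{prop}
The first eigenvalue of such a metric is
\begin{gather}
\Lambda_1=\min\Big\{\lambda(\alpha),\;\min_{\xi\neq0}\Big(|\xi|^2+\frac12\sum_{i<j}\alpha_{ij}|\xi_i-\xi_j|\Big)\Big\}.
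\end{gather}
\end{prop}

\begin{proof}
On vectors of weight $\xi$ the operator $-\triangle$ acts as $|\xi|^2+\sum\alpha_{ij}A_{ij}$. For $\xi=0$ its minimum over non-trivial representations is $\lambda(\alpha)$, by Proposition~\ref{gap}. In general the eigenvalues of $A_{ij}$ are $\ell(\ell+1)-\ell_0^2$ with $\ell\geq\ell_0:=\frac12|\xi_i-\xi_j|$, so that $A_{ij}\geq\ell_0$. Equality holds for all pairs at once in the representation for which $\xi$ is an extremal weight.
\end{proof}

\subsection{The Alon-Puder conjecture for graphs.}
Let $P_{ij}$ be the Haar average over the subgroup $\Un(2)_{ij}\subset\Un(N)$. The operator
\begin{gather}
\cK=\sum_{i<j}\alpha_{ij}(1-P_{ij})
\end{gather}
is minus the generator of the random walk that applies a random element of $\Un(2)_{ij}$ at the rate $\alpha_{ij}$. The following statement is the main conjecture of~\cite{AP} for hypergraphs whose edges have size two.

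\begin{prop}\label{APconj}
Let $N\geq2$ and $\alpha_{ij}\geq0$. The lowest eigenvalue of $\cK$ over all non-trivial irreducible representations of $\Un(N)$ is attained in $V^{(1)}$ or in $V^{(2)}$.
\end{prop}

\begin{proof}
For $N=2$ one has $\cK=\alpha_{12}$ in every such representation, so let $N\geq3$. The torus normalises each $\Un(2)_{ij}$, and hence $\cK$ preserves the weight spaces. On $V_0$ we have $1-P_{ij}=Q_{ij}$, so that $2\cK=\cI+2\cR$ by~(\ref{sphere}). Let $\nu$ be the lowest eigenvalue of $2\cK$ on $V_0^{(1)}\oplus V_0^{(2)}$. Since $2\cK=L$ on $V^{(1)}_0$, we have $\nu\leq\lambda$. We must show that $2\cK\geq\nu$ in every non-trivial irreducible $V$.

On a weight space with $\xi_i\neq0$ one has $P_{ij}=0$ for all $j\neq i$. Applying~(\ref{poinc}) to the indicator of $i$, we get $\cK\geq\sum_{j\neq i}\alpha_{ij}\geq\frac{N-1}{N}\lambda\geq\frac\nu2$ there. Vectors $v\in V_0$ with $\Pi v=0$ are covered by Proposition~\ref{aldous}. It remains to consider $v\in V_0$ with $\Pi v\neq0$, where $V\neq V^{(2)}$.

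If $N=4$, then $\gamma_0\geq2$ by Lemma~\ref{foursym} of Appendix~\ref{appB}. Lemmas~\ref{transfer} and~\ref{four} then give $\la v,2\cK v\ra\geq\lambda\|v\|^2$, as required.

Let $N\neq4$. We first show that~(\ref{Phi}) is exact for $V^{(2)}$. Use the Gaussian scalar product on polynomials, in which the $x_i=|z_i|^2$ are independent and $x_i^k$ has the mean $k!$. The space $V_0^{(2)}$ consists of those quadratic forms in the $x_i$ that are harmonic in $z$. Its only component with $\ell\geq2$ under $\SU(2)_{ij}$ is spanned by the unit vector
\begin{gather}
Y^*_{ij}=\frac{x_i^2-4x_ix_j+x_j^2}{\sqrt{24}}\,,
\end{gather}
so $R_{ij}$ is the projector onto $Y_{ij}^*$. The average of the numerator over $x_j$ is $x_i^2-4x_i+2$, which has mean $0$ and mean square $4$. The family $Y^*_{ij}$ thus has $q=\frac16$ and $q'=0$, and~(\ref{gammas}) gives
\begin{gather}
\gamma_0^*=\frac{N+1}{3}\,,\qquad\gamma_1^*=\frac{N+2}{6}\,,\qquad\gamma_2^*=\frac23\,.
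\end{gather}
Given any $g\in W$, define a vector of $V_0^{(2)}$ by~(\ref{vdec}), using this family and $v'=0$. For this vector every step in the proof of Lemma~\ref{transfer} is an equality. By the definition of $\nu$, the form $\Phi_{2,\nu}$ with the coefficients $\gamma_r^*$ is therefore non-negative on all of $W$.

Now return to $V$ and $v$. Lemma~\ref{test}(c) gives $\gamma_0\geq\gamma_0^*$, and
\begin{align}
\gamma_0\gamma_1^*-\gamma_0^*\gamma_1&=N\left(q-\tfrac16\right)+\left(\tbinom{N-2}{2}\gamma_1^*+(N-3)\gamma_0^*\right)q'\geq0\,,\\
\gamma_0\gamma_2^*-\gamma_0^*\gamma_2&=2(N-1)\left(q-\tfrac16\right)+\tfrac13(N-1)(N-5)\,q'\geq0\,,
\end{align}
where the second line is needed only for $N\geq5$. Hence the coefficients of the non-negative quantities $D$, $X_1(\nu)$, $X_2(\nu)$ in~(\ref{Phi}) are at least as large as for $V^{(2)}$. It follows that $\Phi_{2,\nu}(Jv)\geq0$, and Lemma~\ref{transfer} completes the proof.
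\end{proof}

\section{Conclusion and outlook}

The gap of a free particle on any flag manifold of $\SU(N)$, with any invariant metric, is an eigenvalue of the $m\times m$ matrix~(\ref{Ldef}). In the language of~\cite{BK24}, the spin chain gives the exact gap already at $p=1$, whether or not its Hamiltonian is a sum of commuting Casimir operators. The proof combines the spectral gap theorem for the symmetric group with two local facts: the projectors $Q_{ij}$ commute for disjoint pairs, and they obey Lemma~\ref{three} for overlapping pairs.

Several questions remain. For a general metric, Proposition~\ref{main} gives only lower bounds on the higher levels, and it would be useful to know the least $p$ at which the spin chain reproduces a given number of them. The Alon-Puder conjecture for general hypergraphs is not covered by our argument, which uses a result for the symmetric group available for graphs. Finally, the Weyl group acts on zero weight spaces for every compact group, so the reduction of Section~\ref{reduction} may have analogues for orthogonal and symplectic flag manifolds.

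\appendix

\section{Flag manifold $\cF_{1,2,3,4}$}\label{appA}

For $N=4$ the third condition in~(\ref{conds}) can fail. We compensate for this with the terms on the right of~(\ref{key}) that were discarded before.

\begin{lem}\label{four}
In the setting of Lemma~\ref{transfer}, let $N=4$ and $\gamma_0\geq2$. Then $\Phi_{2,\lambda}(g)\geq0$.
\end{lem}

\begin{proof}
Put $\eta^2=\|g^{(1)}\|^2+2\|g^{(2)}\|^2$ with $\eta\geq0$, and $X_r=X_r(\lambda)$. Since $\|g^{(0)}\|^2=6|\rho|^2$, inequality~(\ref{key}) reads
\begin{gather}\label{key4}
4D+X_1+2X_2\geq\lambda\,(6|\rho|^2+\eta^2)\,.
\end{gather}
Let $e$ and $f$ be the two pairs with the smallest values of $|g|$, ordered so that $|g_e|\leq|g_f|=:y$. We claim that
\begin{gather}\label{claims}
D\geq\lambda y^2\,,\qquad\qquad|\rho|\leq y+\sqrt{7/24}\;\eta\,.
\end{gather}
By~(\ref{poinc}) for the indicator of $e$, the four pairs that share exactly one index with $e$ have total weight at least $\lambda$. On each of them $|g|\geq y$, which proves the first claim.

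For the second claim, let $\chi\in W$ be the indicator of $\{e,f\}$. The space $W_1$ consists of the functions that change sign when a pair is replaced by its complement. The squared norms of $\chi^{(0)},\chi^{(1)},\chi^{(2)}$ are therefore $(\frac23,1,\frac13)$ if $e$ and $f$ intersect, and $(\frac23,0,\frac43)$ if they do not. In both cases $\|\chi^{(1)}\|^2+\frac12\|\chi^{(2)}\|^2\leq\frac76$. By the Cauchy-Schwarz inequality,
\begin{gather}
|g_e+g_f-2\rho|=|\la\chi,g^{(1)}+g^{(2)}\ra|\leq\sqrt{7/6}\;\eta\,,
\end{gather}
and the second claim follows.

Now set $\gamma=\min(\gamma_0,\frac83)$ and $\theta=\frac{\gamma}{2(\gamma-1)}\leq1$. From $q\geq\frac16$ and $q'\leq1$ we get $\gamma_2\leq\gamma_0-1$ and $\gamma_2\leq\frac53$, that is, $\gamma_2\leq\gamma-1$. Hence $\gamma_0\geq2\theta\gamma_2$. Also $\gamma_0\geq\gamma_1$. Using~(\ref{key4}) and then~(\ref{claims}), we find
\begin{align}
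\Phi_{2,\lambda}(g)&\geq2\gamma D+\theta\,(X_1+2X_2)-6\lambda|\rho|^2\nonumber\\
&\geq(2\gamma-4\theta)\,D+\theta\lambda\eta^2-6(1-\theta)\lambda|\rho|^2\nonumber\\
&\geq\frac{\lambda}{2(\gamma-1)}\Big(4\gamma(\gamma-2)\,y^2+\gamma\eta^2-6(\gamma-2)|\rho|^2\Big).\label{last}
\end{align}
For $\gamma=2$ this is non-negative. For $\gamma>2$, the second claim in~(\ref{claims}) and the Cauchy-Schwarz inequality give
\begin{gather}
|\rho|^2\leq\Big(\frac1{4\gamma}+\frac{7(\gamma-2)}{24\gamma}\Big)\Big(4\gamma y^2+\frac{\gamma\,\eta^2}{\gamma-2}\Big).
\end{gather}
The first factor equals $\frac{7\gamma-8}{24\gamma}$, which is at most $\frac16$ because $\gamma\leq\frac83$. Thus~(\ref{last}) is non-negative in this case as well.
\end{proof}

\section{Symmetric vectors for $N=4$}\label{appB}

The next lemma is used only in the proof of Proposition~\ref{APconj}.

\begin{lem}\label{foursym}
In the setting of Lemma~\ref{test}, let $N=4$ and $V\neq V^{(2)}$. Then $\gamma_0\geq2$.
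\end{lem}

\begin{proof}
By construction, $6\gamma_0=\|\sum_{i<j}Y_{ij}\|^2=\|\mathcal Q\psi\|^2$ and $\la\psi,\mathcal Q\psi\ra=6$. It therefore suffices to prove that $\mathcal Q\geq2$ on the subspace of symmetric vectors, which $\mathcal Q$ preserves. For a symmetric unit vector $w$ one has $\la w,\mathcal Qw\ra=2\la w,Mw\ra$, so we need $\la w,Mw\ra\geq1$.

If $V$ has no vector fixed by $\Un(3)\times\Un(1)$, then $M\geq\frac43$ by Lemma~\ref{three}. Otherwise $V=V^{(k)}$ with $k\neq0,2$. By the branching rule, the $\Un(3)$ summands of $V_0$ then have the highest weights $(l,0,-l)$, $0\leq l\leq k$. Let $\omega_0$ and $\omega$ be the squared norms of the components of $w$ with $l=0$ and with $l\geq3$. Lemma~\ref{three} gives
\begin{gather}\label{Mbound}
\la w,Mw\ra\geq\tfrac43(1-\omega_0)+\tfrac4{15}\,\omega\,.
\end{gather}
With $e$ as in Section~\ref{harm}, formula~(\ref{overlap}) gives
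\begin{gather}
\omega_0=|\la\Pi e,w\ra|^2\leq\la e,\Pi e\ra=\frac14\left(1+\frac{6\,(-1)^k}{(k+1)(k+2)}\right).
\end{gather}
For odd $k$ we have $\omega_0\leq\frac14$, and~(\ref{Mbound}) is at least $1$.

For even $k\geq4$ we have $\omega_0\leq\frac3{10}$. By symmetry and~(\ref{casimir}), the expectation of $A_{12}+A_{13}+A_{23}$ in $w$ is $\frac12k(k+3)$. On the summand $(l,0,-l)$ this operator equals $l(l+2)$. Therefore
\begin{gather}
\tfrac12k(k+3)\leq8(1-\omega)+k(k+2)\,\omega\,,\qquad\textrm{so that}\qquad\omega\geq\frac{k^2+3k-16}{2(k^2+2k-8)}\geq\frac14\,.
\end{gather}
Now~(\ref{Mbound}) is at least $\frac{14}{15}+\frac1{15}=1$.
\end{proof}

\begin{thebibliography}{BKK24}

\bibitem[AP26]{AP} G. Alon, D. Puder, \emph{Aldous-type spectral gaps in unitary groups}, arXiv:2603.00353.

\bibitem[Arv93]{Arv} A. Arvanitoyeorgos, \emph{New invariant Einstein metrics on generalized flag manifolds}, Trans. Amer. Math. Soc. 337 (1993), 981--995.

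\bibitem[BK24]{BK24} D. Bykov, A. Kuzovchikov, \emph{The classical and quantum particle on a flag manifold}, arXiv:2404.15900.

\bibitem[BK25]{BK25} D. Bykov, A. Kuzovchikov, \emph{Sigma models from Gaudin spin chains}, arXiv:2508.20889.

\bibitem[BKK24]{BKK} D. Bykov, V. Krivorol, A. Kuzovchikov, \emph{Oscillator calculus on coadjoint orbits and index theorems}, arXiv:2412.21024.

\bibitem[BLP20]{BLP} R. G. Bettiol, E. A. Lauret, P. Piccione, \emph{The first eigenvalue of a homogeneous CROSS}, arXiv:2001.08471.

\bibitem[Cap08]{Cap} P. Caputo, \emph{On the spectral gap of the Kac walk and other binary collision processes}, ALEA 4 (2008), 205--222.

\bibitem[CLR10]{CLR} P. Caputo, T. M. Liggett, T. Richthammer, \emph{Proof of Aldous' spectral gap conjecture}, J. Amer. Math. Soc. 23 (2010), 831--851.

\bibitem[CQS26]{CQS} P. Caputo, M. Quattropani, F. Sau, \emph{Aldous' spectral gap phenomena in stochastic exchange models}, arXiv:2609.10450.

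\bibitem[Fol75]{Fol} G. B. Folland, \emph{Spherical harmonic expansion of the Poisson-Szeg\H{o} kernel for the ball}, Proc. Amer. Math. Soc. 47 (1975), 401--408.

\bibitem[GL19]{GL} L. Grama, K. N. S. Lima, \emph{Bifurcation and local rigidity of homogeneous solutions to the Yamabe problem on maximal flag manifolds}, arXiv:1911.06094.

\bibitem[How95]{How} R. Howe, \emph{Perspectives on invariant theory: Schur duality, multiplicity-free actions and beyond}, Israel Math. Conf. Proc. 8 (1995), 1--182.

\bibitem[Kna88]{Kna} S. Knabe, \emph{Energy gaps and elementary excitations for certain VBS-quantum antiferromagnets}, J. Stat. Phys. 52 (1988), 627--638.

\bibitem[KS23]{KS} S. Kim, F. Sau, \emph{Spectral gap of the symmetric inclusion process}, arXiv:2303.16607.

\bibitem[Lau18]{Lau18} E. A. Lauret, \emph{The smallest Laplace eigenvalue of homogeneous 3-spheres}, arXiv:1801.04259.

\bibitem[Lau20]{Lau20} E. A. Lauret, \emph{Diameter and Laplace eigenvalue estimates for compact homogeneous Riemannian manifolds}, arXiv:2007.07199.

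\bibitem[Mat57]{Mat} Y. Matsushima, \emph{Sur la structure du groupe d'hom\'eomorphismes analytiques d'une certaine vari\'et\'e k\"ahl\'erienne}, Nagoya Math. J. 11 (1957), 145--150.

\bibitem[MU80]{MU} H. Mut\^o, H. Urakawa, \emph{On the least positive eigenvalue of Laplacian for compact homogeneous spaces}, Osaka J. Math. 17 (1980), 471--484.

\bibitem[PP14]{PP} F. Panelli, F. Podest\`a, \emph{On the first eigenvalue of invariant K\"ahler metrics}, arXiv:1411.1880.

\bibitem[Yam79]{Yam} S. Yamaguchi, \emph{Spectra of flag manifolds}, Mem. Fac. Sci. Kyushu Univ. Ser. A 33 (1979), 95--112.

\end{thebibliography}

\end{document}
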